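\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\FL}{\mathcal{F}_\Lambda}
\newcommand{\ep}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Stable and generic singularities]{Stable and generic singularities of nonlinear uniformly elliptic and parabolic equations in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that classical solvability is exceptional for fully nonlinear equations in three space dimensions. There is a finite set of matrices such that any elliptic operator that nearly vanishes on it has singular solutions for an open set of data. Among operators with a given large ellipticity ratio, those with singular solutions contain an open dense set, and for a residual set the solution of $F(D^2u)=|x|^2$ is $C^2$ in no open set. For the corresponding parabolic problems, every smooth initial datum leads to a permanent loss of regularity.
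\end{abstract}
\maketitle

\section{Introduction}
We study viscosity solutions of the parabolic problem
\begin{equation}\label{par}
u_t-F(D^2u)=-f \text{ in } B_1\times(0,\infty),\qquad u=g \text{ on }\partial B_1\times(0,\infty),
\end{equation}
and of its stationary version
\begin{equation}\label{ell}
F(D^2u)=f \text{ in } B_1,\qquad u=g\text{ on }\partial B_1,
\end{equation}
where $B_1\subset\rr^3$. We show that singularities can be stable under perturbations of the equation and the data, and that they are present for a typical nonlinearity $F$.

Let $\Sym$ be the space of real symmetric $3\times3$ matrices. We denote by $\FL$ the set of functions $F:\Sym\to\rr$ that satisfy:
\begin{enumerate}[({F}1)]
\item $\Lambda^{-1}\tr N\le F(M+N)-F(M)\le\Lambda\tr N$ for all $M$ and all $N\ge0$; and,
\item $F(0)=0$.
\end{enumerate}
With locally uniform convergence, $\FL$ is a compact metric space. Our first result does not need uniform ellipticity, only:
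\begin{enumerate}[({F}1)]\setcounter{enumi}{2}
\item $F$ is continuous and nondecreasing, and $F(M+tI)\ge F(M)+t$ for all $t\ge0$.
\end{enumerate}

\begin{thm}\label{thm:stable}
There exist a finite set $\mathcal E\subset\Sym$ and $\varepsilon_0>0$ with the following properties.
\begin{enumerate}
\item There is a smooth uniformly elliptic operator that satisfies (F3) and vanishes on $\mathcal E$.
\item Assume $F$ satisfies (F3) and $|F|\le\varepsilon_0$ on $\mathcal E$. Assume $u\in C(\bar B_{10})$ satisfies $|F(D^2u)|\le\varepsilon_0$ in the viscosity sense, and $|u-x_1x_2x_3|\le\varepsilon_0$ on $\partial B_{10}$. Then $u$ fails to be twice differentiable at some point of $B_{10}$.
\end{enumerate}
\end{thm}

Thus finitely many approximate values of $F$ force a singularity. For such $F$ and boundary data near $x_1x_2x_3$, no $C^2$ function is even an approximate solution. Next we show that this situation is the typical one.

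\begin{thm}\label{thm:generic}
There is a constant $\Lambda_0$ such that the following hold for all $\Lambda\ge\Lambda_0$.
\begin{enumerate}
\item Let $g\in C(\partial B_1)$, and assume $f\in C^\infty(\bar B_1)$ is not constant on any line segment. For $F$ in a residual subset of $\FL$, the solution of \eqref{ell} is $C^2$ in no open subset of $B_1$.
\item Let $f=0$. For every $F$ in an open dense subset of $\FL$ there is a nonempty open set of $g\in C(\partial B_1)$ for which \eqref{ell} has no classical solution.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:parabolic}
Let $\Lambda\ge\Lambda_0$, and consider solutions $u$ of \eqref{par} with initial datum in $C^2(\bar B_1)$, equal to $g$ on $\partial B_1$.
\begin{enumerate}
\item Let $f$ be as in Theorem \ref{thm:generic}(1) and let $g$ be smooth. For $F$ in a residual subset of $\FL$, for every initial datum and every ball $B\subset B_1$, we have $u(\cdot,t)\notin C^2(B)$ for all large $t$.
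\item Let $f=0$. For every $F$ in an open dense subset of $\FL$ there is a smooth $g$ such that, for every initial datum, $u(\cdot,t)\notin C^2(B_1)$ for all large $t$.
\end{enumerate}
\end{thm}

The dimension cannot be lowered: second derivative estimates hold in the plane by the work of Nirenberg \cite{Ni} and, for parabolic equations, Andrews \cite{An}. Some lower bound on $\Lambda$ is needed because of the Cordes--Nirenberg estimates. We do not compute $\Lambda_0$, and we do not know if the first part of Theorem \ref{thm:generic} holds for $f=0$ and generic $g$.

Our motivation comes from the approximation of \eqref{par}. Caffarelli and Souganidis \cite{CS} and Turanova \cite{Tu} obtained error estimates for monotone schemes without assuming that $F$ is convex. The chief difficulty in those papers is that the solution has controlled second-order expansions only outside of small sets. It is natural to ask if this difficulty is confined to rare equations or to high dimensions. Our results show that it is not.

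Solutions are classical when $F$ is convex or concave, by the Evans--Krylov theorem (see \cite{CC}). The first nonclassical solution was found by Nadirashvili and Vl\u adu\c t \cite{NV1} in dimension twelve, and the dimension was lowered to five in \cite{NTV,NV2}. These examples are homogeneous functions. In dimension three, homogeneous solutions of degree two are quadratic (see \cite{HNY}). Chu \cite{Chu1,Chu2} recently constructed further examples in dimensions five and higher, some with large singular sets, and he records the existence of nonclassical solutions in dimensions three and four as open. Silvestre \cite{Si} gave a computer-assisted parabolic example. In all of these works the operator is built to fit a given function. In the positive direction, solutions are smooth outside a closed null set when $F$ is smooth \cite{Sa,ASS}.

The proofs have three parts. The first is a compactly supported perturbation of $P=x_1x_2x_3$ that contains a small affine copy of $P$. Iterating it produces a $C^{1,1}$ function whose Hessians run through a closed loop as the scale decreases. As in \cite{NV1}, the condition to verify is that no two Hessians differ by a definite matrix. We switch terms on and off with cutoffs, in the manner of Pli\'s \cite{Pl}. Multiscale constructions for \emph{linear} equations in dimension three appear in \cite{LST}.

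The second part makes the loop stable. We prescribe $F$ near the Hessians of $P$ so that the linearized equation removes, to any given accuracy, every perturbation except the multilinear ones. These come from symmetries of the equation, so errors are reset at each scale. The third part inserts the loop into an arbitrary equation by changing $F$ in a small ball of $\Sym$.

The paper is arranged as follows. Section \ref{sec:prelim} contains notation and known results. We construct the loop in Section \ref{sec:loop} and prove the stability estimate in Section \ref{sec:key}. Theorems \ref{thm:stable}, \ref{thm:generic} and \ref{thm:parabolic} are proved in Sections \ref{sec:stable}, \ref{sec:generic} and \ref{sec:par}. The appendix contains a lemma on linear equations.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We write $x=(z,x_3)$ with $z=x_1+ix_2$, and $A:M=\tr(AM)$. For $M\in\Sym$ we let $\|M\|$ be the operator norm and $M'$ the upper left $2\times2$ block, and we set
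\[
T=M_{11}+M_{22},\quad \Phi=M_{11}-M_{22}-2iM_{12},\quad \Psi=(M_{13},M_{23}),\quad Z=M_{33}.
\]
When $M$ is the Hessian of a function, we regard these as functions of $x$. For $P$ we have $T=Z=0$, $\Phi=-2ix_3$ and $\Psi=(x_2,x_1)$. For $\re H(z)$ with $H$ holomorphic we have $T=0$ and $\Phi=2H''$. Given two points $x,\bar x$, we write $[f]=f(x)-f(\bar x)$. We will often use
\begin{equation}\label{pos}
M>0\quad\Longrightarrow\quad |\Phi|<T,\quad Z>0,\quad |\Psi|^2<TZ,
\end{equation}
and its non-strict version for $M\ge0$.

We define $\gap M=\min\{\lambda_{\max}(M),-\lambda_{\min}(M)\}$. This function is $1$-Lipschitz and is positive exactly on indefinite matrices. We have $\gap D^2P(x)\ge|x|/2$ and $\|D^2P(x)\|\le2|x|$. Applying \eqref{pos} to $M-\lambda_{\min}I$ and to $\lambda_{\max}I-M$ gives
\begin{equation}\label{gapbd}
T\ge0\ge Z\quad\Longrightarrow\quad \gap M\ge\max\Big\{\frac{|\Phi|-T}2,\ \frac{|\Psi|^2}{4\|M\|}\Big\}.
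\end{equation}
A polynomial is \emph{multilinear} if it is affine in each $x_i$. A \emph{cubic} is a homogeneous polynomial of degree three. A cubic $C$ is \emph{nondegenerate} if $x\mapsto D^2C(x)$ is injective.

\subsection{Achronal sets and normalized operators}
\begin{defn}
A set in $\Sym$ is \emph{achronal} if no two of its elements differ by a positive definite matrix. A function on $\rr^3$ is achronal if its set of Hessians is. An operator $F$ is \emph{normalized} if it is nondecreasing and $F(M+tI)=F(M)+t$ for all $t$.
\end{defn}
Normalized operators are $1$-Lipschitz. If $F$ satisfies (F3), then $F(M-\hat F(M)I)=0$ defines a normalized operator $\hat F$, which has the sign of $F$ and satisfies $|\hat F|\le|F|$. If $\Sigma$ is achronal, then
\begin{equation}\label{Fpm}
F^-_\Sigma(M)=\sup_{N\in\Sigma}\lambda_{\min}(M-N)\quad\text{and}\quad F^+_\Sigma(M)=\inf_{N\in\Sigma}\lambda_{\max}(M-N)
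\end{equation}
are normalized and vanish on $\Sigma$.

\subsection{Known results}
For normalized operators and for operators in $\FL$, the comparison principle holds and the Dirichlet problem in a ball is solvable \cite{CIL,HL}. In particular, if $F$ is normalized, $F(D^2v)=0$ and $|F(D^2u)|\le\tau$ in $B_R$, then
\begin{equation}\label{comp}
\sup_{B_R}|u-v|\le\sup_{\partial B_R}|u-v|+\tau R^2/2.
\end{equation}
We denote the solution of \eqref{ell} by $u_F$. It depends continuously on $F\in\FL$ and on $g$. If $\psi$ is continuous, $|F(D^2v)-f|\le\psi$ and $v=g$ on $\partial B_1$, then the Alexandroff--Bakelman--Pucci estimate \cite{CC,CCKS} gives
\begin{equation}\label{abp}
\|u_F-v\|_{L^\infty}\le C\|\psi\|_{L^3}.
\end{equation}
A $C^1$ function that is smooth away from one point, and satisfies an elliptic inequality there, satisfies it in the viscosity sense everywhere. To see this, tilt the test function to move the contact point.

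We use Savin's theorem \cite[Theorem 1.1]{Sa}, combined with the Schauder estimates, in the following form.

\begin{thm}\label{savin}
Let $u$ be a smooth solution of $F(D^2u)=f$ in a closed ball, with $F$ smooth and uniformly elliptic in a neighborhood $\mathcal U$ of the Hessians of $u$. Let $u_j$ solve $F_j(D^2u_j)=f_j$, where the $F_j$ are continuous and nondecreasing on $\Sym$. Assume $F_j\to F$ smoothly in $\mathcal U$, $f_j\to f$ smoothly, and $u_j\to u$ uniformly. Then $u_j\to u$ in $C^k$ on smaller balls, for every $k$. If $F_j=F$ in $\mathcal U$ and $f_j=f$, then on smaller balls $\|u_j-u\|_{C^k}$ is bounded by a constant times $\sup|u_j-u|$ for large $j$.
\end{thm}

Solutions are twice differentiable almost everywhere \cite{CCKS}. Hence, if $F\in\FL$ and $f$ are smooth, then $u_F$ is smooth on an open set of full measure, its \emph{regular set} (see \cite{Sa,ASS}).

\section{A closed loop of Hessians}\label{sec:loop}
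\begin{prop}\label{loop}
There exist $w\in C_c^\infty(B_{1/4})$, a quadratic polynomial $q$, numbers $\lambda,\rho\in(0,1)$, and an affine map $\phi(x)=x_c+Sx$ with $\phi(\bar B_{10})\subset B_{1/4}$, such that $u=P+w$ satisfies
\[
u\circ\phi=q-\lambda P\ \text{ in }B_{10},\qquad S^3=-\rho I,\qquad \lambda^3=\rho^2 .
\]
Moreover, define $\Theta(M)=D^2u(x_c)-\lambda S^{-T}MS^{-1}$ and
\[
\Sigma_0=D^2u\big(\bar B_{10}\setminus\phi(B_{10})\big),\qquad \Sigma=\bigcup_{j=0}^5\Theta^j\Sigma_0,\qquad \Pi=\{D^2P(x):|x|\ge1/4\}.
\]
Then:
\begin{enumerate}
\item $\Sigma\cup\Pi$ is achronal;
\item $\gap(M-N)$ is bounded below by a positive constant for $M=D^2P(x)$ with $1/3\le|x|\le9$ and $N\in\Sigma\setminus\Pi$, and also for $M\in\Pi$ and $N\in\Theta^j\Pi$ with $1\le j\le5$.
\end{enumerate}
\end{prop}

The linear part of $\Theta^3$ is minus the identity, so $\Theta^6$ is the identity. We define
\begin{equation}\label{U}
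U=P+\sum_{j\ge0}(-\lambda)^j\,w\circ\phi^{-j}.
\end{equation}
Then $U\in C^{1,1}_{\rm loc}$, $U=P$ outside $B_{1/4}$, and $U\circ\phi=q-\lambda U$ in $B_{10}$. Away from the fixed point of $\phi$, the function $U$ is smooth, and its Hessians in $B_{10}$ lie in $\Sigma$.

\subsection{Outline}
We first add to $P$ a convex crease of thickness $\ep$ along $\{x_3=0\}$, on which $Z$ is of order $1/\ep$. The crease is created in a region where a harmonic function $h(z)$ is negligible, and it extends into a region where $h$ is not. There we give the strength of the crease a narrow dip. Next to the dip, the function is close to a nondegenerate cubic in a box with sides $\ep^{1/3},\ep^{1/3},\ep$ and with amplitude $\ep$. The amplitude is much larger than the volume of the box to the power $2/3$, and this is the gain that allows the loop to close. We then deform the cubic into $P$ and add a second, milder crease. At its top $Z$ is maximal and $T$ is minimal, which keeps different generations apart.

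\subsection{Statement of the lemmas}
We fix a small $\eta>0$ and put $R=e^{1/\eta}$. For a large integer $\nu$ we set
\[
\ep=R^{-\nu},\qquad \delta=\nu^{-8},\qquad \sigma=\nu^{-10}.
\]
In this section, constants may depend on $\eta$ but not on $\nu$, and $o(1)$ refers to $\nu\to\infty$. We write $X\approx\ep^a$ if $\ep^{a+C_*\eta}\le X\le\ep^{a-C_*\eta}$ for large $\nu$, with an \emph{absolute} constant $C_*$. For example, $\delta\approx1$ and $16^\nu\approx1$.

Given $b\ge1$, we call $M$ \emph{tame} if $\|M'\|\le b$, $M\ge-bI$, and either $M\le bI$ or $M'\le-b^{-1}I$. We call $N$ \emph{remote} if $\gap N\ge2b$ and $\lambda_{\max}(N')\ge0$. Directly from the definitions,
\begin{equation}\label{tr}
M\text{ tame},\ N\text{ remote}\quad\Longrightarrow\quad\gap(M-N)\ge 1/b .
\end{equation}

Given two concentric discs, there is a radial function $k_0$, compactly supported in the larger one, with $\Delta k_0\ge-4$ everywhere and $D^2k_0=-2I$ in the smaller one. A \emph{well} is a product $k=k_0(z)\chi_0(x_3)$, where $0\le\chi_0\le1$ is a cutoff function. Every well has $T\ge-4$.

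Let $\psi(r)=r\exp(-1/r)$ for $r>0$ and $\psi(r)=0$ otherwise. This function is smooth and convex. Let $\varphi$ be a smooth even convex function with $\varphi(s)=|s|$ for $|s|\ge1$, such that $\varphi''$ is constant and maximal on $[-\frac12,\frac12]$. We consider two types of data:
\begin{enumerate}[(a)]
\item $\theta=\ep+\psi(|z|-R)$, $\omega=(\theta^2+x_3^2)^{1/2}$, $a=\psi(x_1-1)$, and $h=\re H$, where $H$ is the multiple of $z^{2-\nu}$ with $H''=(8z)^{-\nu}$. Here $\Omega=\{x_1\ge\frac12,\ |z|\le R+1\}$.
\item $\theta=\ep_1+\psi(|z|-R)$ with $\ep\le\ep_1\le\delta^2$, $\omega=\theta\varphi(x_3/\theta)$, $a=1$, and $h=0$. Here $\Omega=\{|z|\le R+1\}$.
\end{enumerate}
Let $E=\Omega\times[-1,1]$. We fix a well $k$ such that $|z|^2+k$ is affine on $E$, and a cutoff $\chi$ equal to $1$ near $\supp k$. In case (a) we choose $\supp\chi\subset\{x_1>\frac14\}$. We define
\begin{equation}\label{crease}
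v=P+\tau(|z|^2+k)+\chi\,(h+\delta a\omega).
\end{equation}

\begin{lem}\label{lem:crease}
There are $\tau>0$ and $b\ge 2/\tau$ such that, for large $\nu$ and in both cases, $v$ is achronal and has $T\ge0$ everywhere, and the Hessian of $v-\tau|z|^2$ is tame on $\supp\chi$.
\end{lem}

Let $C_0=-\frac16\re z^3+2x_1x_3^2$ and $\mathsf D=\diag(1,1,\delta/\ep)$.

\begin{lem}\label{lem:dip}
The function $v$ of type (a) can be modified inside $Q=\{|z-2|\le3\sigma^2,\ |x_3|\le3\ep\sigma\}$ to give a smooth achronal function $v_2$ with the following properties. There are $x_*\in Q$ and numbers $\ell\approx\ep^{1/3}$, $\ell_3\approx\ep$, $\lambda_*\approx\ep$, and $r,\vartheta\approx1$ in $(0,1)$, such that
\[
\hat v(x)=\lambda_*^{-1}(v_2-q_*)\big(x_*+(\ell z,\ell_3x_3)\big),
\]
where $q_*$ is the second-order Taylor polynomial of $v_2$ at $x_*$, satisfies
\begin{equation}\label{socket}
T\ge0\text{ everywhere},\qquad |D^3(\hat v-C_0)|=o(1)\text{ in }B_r,\qquad \gap D^2\hat v\ge\vartheta\text{ outside }B_r.
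\end{equation}
The image of $B_r$ lies in $Q$. In addition,
\begin{equation}\label{small}
\pm D^2(v_2-v)\le o(1)\mathsf D\qquad\text{and}\qquad \lambda_*\diag(\ell^{-2},\ell^{-2},\ell_3^{-2})\le o(1)\mathsf D .
\end{equation}
\end{lem}

\begin{lem}\label{lem:steer}
The function $\hat v$ can be modified inside $B_r$ to give a smooth achronal function $\tilde v$, with $\|D^2\tilde v\|\le C$ in $B_r$, such that for some quadratic polynomial $\tilde q$ and some $r'\approx1$ with $r'\le r$, the function $\tilde v-\tilde q$ equals $P$ in $B_{r'}$, has $T\ge0$ everywhere, and has $\gap D^2(\tilde v-\tilde q)\ge cr'$ outside $B_{r'}$.
\end{lem}

We first deduce the proposition from these lemmas and prove them afterwards.

\subsection{Proof of Proposition \ref{loop}}
Choose $L\ge12b$ so that $B_{L/4}$ contains the supports of the cutoffs $\chi$ of both types. Then $D^2P(x)$ is remote for $|x|\ge L/3$. We prove the proposition with all radii multiplied by $L$. Replacing $u$ by $L^{-3}u(Lx)$ then gives the stated form.

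\emph{Step 1: the second crease.} For $r''=cr'$ with $c$ small, the function $(r'')^{-3}(\tilde v-\tilde q)(r''x)$ equals $P$ in $B_L$ and has remote Hessians outside $B_L$. We add to it $v-\tau|z|^2-P$, with $v$ of type (b). By Lemma \ref{lem:crease} and \eqref{tr}, the result is achronal. In $B_{\ep_1/2}$ it equals $P$ plus a quadratic polynomial. Let $N_c$ be its Hessian at the origin.

At every point $T\ge T(N_c)$, and in $B_L$ we have $Z\le Z(N_c)$. Let $M$ be the Hessian at a point with $\ep_1/2\le|x|\le L$. Then $\|M-N_c\|\le C/\ep_1$, and $M-N_c$ has $|\Psi|\ge c\ep_1$ or $|\Phi|-T\ge c\ep_1$. So \eqref{gapbd} gives $\gap(M-N_c)\ge c\ep_1^3$. For $|x|\ge L$ the same bound follows from \eqref{tr}.

We return to the original variables, subtract $\tau|z|^2$, and call the resulting achronal function $u=P+w$. Let $x_c$ be the center of the second crease, $M_c=D^2u(x_c)$, and $K=Z(M_c)$. Outside the second crease we have $Z\le C\delta/\ep$. Since $\lambda_*r''\ell_3^{-2}\approx\ep^{-1}$, we can choose $\ep_1\approx1$ so that $K\ge1/\ep$. Then
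\begin{equation}\label{extreme}
T(M)\ge T(M_c)\quad\text{and}\quad Z(M)\le K\qquad\text{for every Hessian $M$ of $u$}.
\end{equation}
In $Q$ we have $D^2v\ge-C_1I+c\,(\delta/\ep)\,e_3\otimes e_3$ with $C_1$ absolute. By \eqref{small}, all the later modifications change $M'$ by $o(1)$ and decrease the Hessian by at most $o(1)\mathsf D$. We may assume $b\ge C_1+2$. Hence $D^2u$ is tame on $\supp w$, and $M_c'\le-b^{-1}I$.

\emph{Step 2: the scaling.} By Step 1 there are $\ell_1\approx\ep^{1/3}$, $\ell_2\approx\ep$ and $\lambda_1\approx\ep$ with the following property. In the variables $x=x_c+(\ell_1Y_1,\ell_1Y_2,\ell_2Y_3)$, the function $u/\lambda_1$ minus a quadratic polynomial equals $P(Y)$ for $|Y|\le1$, and its Hessian has gap at least $\ep^{C_*\eta}$ for $|Y|\ge1$. We put
\[
\kappa^3=\ell_1^4\ell_2^2\lambda_1^{-3},\qquad Y=\kappa(X_3,X_1,-X_2),\qquad \lambda=\kappa^3\lambda_1,\qquad \rho=\kappa^3\ell_1^2\ell_2,
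\]
and let $\phi$ be the map $X\mapsto x$. Then $S^3=-\rho I$, $\lambda^3=\rho^2$ and $\kappa\approx\ep^{1/9}$. For small $\eta$ and large $\nu$ we obtain $u\circ\phi=q-\lambda P$ in $B_{10L}$. We also obtain that each element of $\Theta^{-1}\Sigma_0$ belongs to $\Pi$ or has gap at least $30L$.

\emph{Step 3: different generations.} The diagonal of $\Theta^{-1}N$ is
\begin{equation}\label{diagmap}
\big(\Lambda_1(M_c-N)_{22},\ \ \Lambda_2(K-N_{33}),\ \ \Lambda_1(M_c-N)_{11}\big),\qquad \Lambda_1\approx\ep^{-4/9},\quad\Lambda_2\approx\ep^{8/9}.
\end{equation}
For small $\eta$, the numbers $\Lambda_1$ and $\Lambda_2K$ tend to infinity, and $\Lambda_1^2=o(K)$. Call a matrix $N$ \emph{split} if $N_{22}\ge30L$ and $N_{11}\le-30L$. By \eqref{diagmap}, if $N_{22}\ge0$ and $N_{33}\le K/2$, then $\Theta^{-1}N$ is split.

Let $N\in\Sigma_0\cup\Pi$, so that $|N_{11}|,|N_{22}|\le b$. By \eqref{extreme} and \eqref{diagmap}, the matrix $N_1=\Theta^{-1}N$ satisfies
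\begin{equation}\label{signs}
(N_1)_{22}\ge0\ge(N_1)_{11}+(N_1)_{33}.
\end{equation}
Also $|(N_1)_{11}|+|(N_1)_{33}|\le C\Lambda_1$, and hence $|(\Theta^{-2}N)_{33}|\le C\Lambda_1^2$. It follows that $\Theta^{-2}N$ and $\Theta^{-3}N$ are split. If $N\in\Pi$, then $\Theta^{-1}N$ is split as well.

Consequently, the elements of $\Theta^{-j}(\Sigma_0\cup\Pi)$, for $j=1,2,3$, either lie in $\Pi$ or are remote with gap at least $30L$. Each element $M$ of $\Sigma_0$ is tame or has norm at most $20L$. So in the second case their difference with $M$ has gap at least $1/b$. Furthermore, all of them have a nonnegative and a nonpositive diagonal entry, by \eqref{signs} or by being split. They therefore cannot differ from an element of $\Pi$ by a definite matrix. Finally, $\Sigma_0\cup\Pi$ is achronal because $u$ is.

Since $\Theta^6$ is the identity and the linear part of $\Theta$ preserves definiteness, these cases cover all pairs, and (1) follows. The same cases give (2), once we note that $D^2P(x)$ is remote for $|x|\ge L/3$ while the elements of $\Sigma_0\setminus\Pi$ are tame. \qed

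\subsection{Proofs of the lemmas}
\begin{proof}[Proof of Lemma \ref{lem:crease}]
In this proof the constants do not depend on $\tau$. On bounded intervals we have $|\psi^{(i)}|\le C\nu^{2i}(\ep+\psi)$, as one sees by treating $r\ge1/(2\log(1/\ep))$ and smaller $r$ separately. The function $\omega$ is homogeneous of degree one in $(\theta,x_3)$ and comparable to $\theta+|x_3|$. Therefore,
\begin{equation}\label{symbol}
|D_z^i\partial_3^j(\delta a\omega)|\le C\delta\nu^{2i}\omega^{1-j}\qquad\text{on }\supp\chi,\quad i+j\le3 .
\end{equation}
Also $h=o(1)$ in $C^3(\supp\chi)$, and $|D^3h|=o(\ep)$ for $|z|\ge R-1$.

Let $E^-$ be the set where $|z|\le R+\frac12$, $|x_3|\le\frac12$ and, in case (a), $x_1\ge1$. Outside $E^-$, the second and third derivatives of $v-P$ are bounded by $C\tau$. In $E$, all entries of $D^2(v-P)$ except $Z$ are $o(1)$, and
\begin{equation}\label{TZ}
T\le C\delta\nu^4\omega,\qquad 0\le Z\le C\delta/\omega .
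\end{equation}
Tameness follows: if $|x_3|\ge\tau/2$ the Hessian is bounded, and at points of $E$ with $|x_3|\le\tau/2$ the block $M'$ of $v-\tau|z|^2$ is at most $-\tau I$.

The function $\omega$ is convex in $z$, and $a'\partial_1\omega\ge0$. So $a\omega$ is subharmonic in $z$, and $T\ge0$ where $\chi=1$. Elsewhere $T=4\tau+o(1)$.

Suppose now that $[D^2v]>0$ for two points $x,\bar x$. We have $[T]\le T(x)\le C\tau$ and $[Z]\le Z(x)+C\tau$, so $[T][Z]\le C\tau^2$. By \eqref{pos}, $|[\Psi]|+|[\Phi]|\le C\tau$, and therefore $|x-\bar x|\le C\tau$. If $\tau$ is small, the two points lie in a ball contained in one of the three regions below.

\emph{The complement of $E^-$.} Here $\gap[D^2v]\ge(\frac12-C\tau)|x-\bar x|$, which is a contradiction.

\emph{The set $E\cap\{|z|\ge R-1\}$ in case (a), or $E$ in case (b).} By \eqref{TZ}, $[T][Z]\le T(x)Z(x)\le C\delta^2\nu^4$, so $|[z]|\le C\delta\nu^2$. Hence $\theta$ is comparable at the two points. Write $\omega=\omega(x)$. By \eqref{symbol}, the horizontal block of $[D^2(v-P)]$ is $o(1)(|[x_3]|+\omega|[z]|)$. Thus $|[\Phi]|<[T]$ gives $|[x_3]|\le o(1)\omega|[z]|$. Using \eqref{symbol} again, we find
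\[
[T]\le o(1)\,\omega|[z]|,\qquad [Z]\le o(1)\,\omega^{-1}|[z]|,\qquad |[\Psi]|\ge\tfrac12|[z]| .
\]
This contradicts \eqref{pos}.

\emph{The set $E\cap\{|z|\le R\}$ in case (a).} Here $\theta=\ep$, and we have the exact formulas
\[
T=\delta a''\omega,\qquad Z=\delta a\ep^2\omega^{-3},\qquad \Psi_2=x_1 .
\]
Let $p=\sqrt{a''}$ and $q=\sqrt a$, which are Lipschitz. We use bars for values at $\bar x$, and set $d=|[x_1]|$ and $\gamma=(\bar\omega/\omega)^{1/2}$. Since $[T],[Z]>0$ and $\ep\le\omega$, we have $p>\gamma\bar p$, $q>\gamma^{-3}\bar q$, and
\[
[T][Z]\le4\delta^2pq\,(p-\gamma\bar p)(q-\gamma^{-3}\bar q).
\]
If $\gamma\ge1$, then $p-\gamma\bar p$ and $p(1-\gamma^{-1})$ are both at most $p-\bar p\le Cd$. Hence $p(q-\gamma^{-3}\bar q)\le3pq(1-\gamma^{-1})+Cd\le Cd$. If $\gamma\le1$, then $q-\gamma^{-3}\bar q$ and $q(1-\gamma)$ are at most $q-\bar q\le Cd$, and hence $q(p-\gamma\bar p)\le Cd$. In both cases \eqref{pos} yields $d^2<C\delta^2d^2$, which is impossible.
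\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dip}]
\emph{Step 1: the modification.} We use the variables $z=2+\sigma^2y$ and $x_3=\ep\sigma s$, and set $V=v/(\delta\ep\sigma^4)$. Thus $Q=\{|y|\le3,|s|\le3\}$. Let $a_j=a^{(j)}(2)>0$, $\beta=16^{-\nu}$, and $\Xi=\nu\beta\sigma^2/(2\delta\ep)\approx\ep^{-1}$. Taylor expansion gives, on bounded sets,
\[
V=q_0+\re G(y)+\tfrac12a_1y_1s^2-\tfrac18a_0s^4+W .
\]
Here $q_0$ is a quadratic polynomial with $T=a_2$, the function $G$ is holomorphic with $G'''=-\Xi(1+o(1))$ and $G''''=o(\Xi)$, and $W=o(1)$ in $C^3$. The cubic part of $P$ is included in $W$, because $\sigma/\delta\to0$.

Let $m=\eta$, and define $\mu\approx\ep^{1/3}$ by $\mu^{m-3}=\Xi$. Fix a smooth radial function $\hat A$ with $\Delta\hat A=4$ for $|y|\le2$, $0<\Delta\hat A\le4$ everywhere, and $\Delta\hat A=|y|^{m-2}$ for large $|y|$. Let $A$ be $\delta\mu^m\hat A(y/\mu)$ times a cutoff that equals $1$ for $|y|\le1$ and is supported in $|y|<2$. With $\varrho=\mu+|y|$, we have
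\begin{equation}\label{A}
|D^jA|\le C\delta\varrho^{m-j},\qquad\text{and}\qquad \Delta A\ge c\delta\varrho^{m-2}\ \text{ for }|y|\le1 .
\end{equation}
Let $\zeta\ge0$ be smooth and nonincreasing on $[0,\infty)$, with $\zeta(t)=1-t$ near $0$ and $\zeta(t)=0$ for $t\ge1$. We abbreviate $\zeta=\zeta(s^2)$. Let $\chi_1$ be a cutoff supported in $Q$ and equal to $1$ on $Q'=\{|y|\le2,|s|\le2\}$. We define $v_2$ through
\[
V_2=V-\chi_1W-A\zeta .
\]
The first bound in \eqref{small} follows from \eqref{A}, since $\delta\ep\mu^{m-2}=o(\nu\beta\sigma^2)$. Because $|\zeta'|^2\le C\zeta$, \eqref{A} also gives
\begin{equation}\label{mixed}
|D_y\partial_s(A\zeta)|^2\le C\delta\,\zeta\Delta A\qquad\text{for }|y|\le1 .
\end{equation}

\emph{Step 2: localization.} Let $x\in Q$ and $\bar x\notin Q$. We claim that $\bar x$ has bounded coordinates $(\bar y,\bar s)$ in each of the two cases
\[
\text{(i) }\ D^2V_2(\bar x)\ge D^2V_2(x)-\diag(\mu^{-2},\mu^{-2},1),\qquad\quad\text{(ii) }\ D^2V_2(\bar x)<D^2V_2(x).
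\]
For the Hessian of $v_2$ in the original variables, we have at $x$
\[
\Phi=2\beta+O(\nu\beta\sigma^2),\qquad -o(\nu\beta\sigma^2)\le T\le C\delta\ep,\qquad Z=(\delta/\ep)(a_0+O(\sigma^2)).
\]

In case (i), $Z(\bar x)\ge(\delta/\ep)(a_0-C\sigma^2)$. So $\bar x\in E$ and $\bar\omega\le C\ep$, and by \eqref{symbol} we have $T(\bar x)=O(\ep)$ and $\Phi(\bar x)=2H''(\bar z)+O(\ep)$. Then \eqref{pos} gives $(2/\bar z)^\nu=1+O(\nu\sigma^2)$, so $\bar z=2e^{2\pi ij/\nu}+O(\sigma^2)$ for some $j$. The bound on $Z(\bar x)$ now reads
\[
a(\bar x_1)(1+\sigma^2\bar s^2)^{-3/2}\ge a_0-C\sigma^2 .
\]
Since $a$ is increasing and $\sigma\nu\to0$, this forces $e^{2\pi ij/\nu}=1$ and $|\bar s|\le C$.

In case (ii), $0\le T(\bar x)<T(x)$. So $\zeta\Delta A\le C$ at $x$, and by \eqref{mixed} the term $A\zeta$ contributes $o(1)$ to the mixed derivatives of $V_2$ there. In the original variables, \eqref{pos} gives $\Psi(\bar x)=(0,2)+O(\delta)$ and $|[\Phi]|\le C\delta\ep$. These place $\bar x$ in $E$, with $\bar z=2+O(\delta)$. From $T(\bar x)=\delta a''\bar\omega\le C\delta\ep$ we get $|\bar x_3|\le C\ep$. The bound on $[\Phi]$, together with $\delta\nu\to0$, then gives $|\bar y|\le C$. For the Hessian of $V_2$ we now have $[T]\le o(1)$, $[Z]\le C(1+\bar s^2)$ and $|[\Psi]|\ge c|\bar s|-C$. So \eqref{pos} implies $|\bar s|\le C$, and the claim is proved.

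\emph{Step 3: achronality.} From now on $T,\Phi,\Psi,Z$ refer to $V_2$. Let $x,\bar x$ have bounded coordinates, and suppose $|[\Phi]|\le|[T]|+\gamma\mu^{m-2}$ for some $0\le\gamma\le1$. We write $\ep'$ for a quantity that is $o(1)$ and that vanishes when both points are in $Q'$. It accounts for the term $(1-\chi_1)W$. By \eqref{A},
\[
[\zeta D^2A]=D^2A(y)[\zeta]+O(\delta\,\Xi|[y]|),
\]
while $|[G'']|\ge\frac12\Xi|[y]|$. Therefore,
\begin{align}
\Xi|[y]|&\le C\delta\varrho^{m-2}|[\zeta]|+\ep'|[s]|+C\gamma\mu^{m-2},\label{dy}\\
[T]&=-\Delta A(y)[\zeta]+O\big(\delta^2\varrho^{m-2}|[\zeta]|+\ep'|[s]|+\gamma\delta\mu^{m-2}\big),\label{dT}\\
[Z]&=-\big(\tfrac32a_0+o(1)\big)[s^2]+O\big(\ep'|[s]|+\gamma\delta\mu^m\big).\label{dZ}
\end{align}
For \eqref{dZ} we used \eqref{dy} and the fact that $\partial_s^2\zeta$ is a smooth function of $s^2$.

Suppose $[D^2V_2]>0$. By Lemma \ref{lem:crease} and Step 2, the above applies with $\gamma=0$. In particular $|[y]|\le o(\mu)|[s]|$. There are three cases.

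If $|y|\le1$ and $|s|,|\bar s|\le2$, then $\ep'=0$. Since $[Z]>0$, \eqref{dZ} gives $[s^2]<0$, so $[\zeta]\ge0$. Then \eqref{dT} and \eqref{A} give $[T]\le0$, a contradiction.

If $|y|\ge1$, or if $|s|,|\bar s|\ge1$, then $[T]=o(1)|[s]|$, $|[Z]|\le C|[s]|$ and $[\Psi_1]=(a_1+o(1))[s]$. This contradicts \eqref{pos}.

In the remaining case $|y|\le1$, and $[Z]>0$ forces $|s|<1$ and $|\bar s|>2$. Then $[T]>0$ and \eqref{dT} imply that $\zeta\Delta A$ at $x$ and $[T]$ are both $o(1)$. By \eqref{mixed}, $|[\Psi]|\ge a_1/2$, and this again contradicts \eqref{pos}. Hence $v_2$ is achronal.

\emph{Step 4: the point $x_*$.} Let $x_*$ be the point $y=\mu$, $s=0$. There $T=a_2-4\delta\mu^{m-2}$, which is the global minimum of $T$. Put $y=\mu(1+\hat y)$ and $s=\hat s/\sqrt\delta$, and divide $V_2$ by $\mu^m$. This corresponds to
\[
\ell=\sigma^2\mu,\qquad \ell_3=\ep\sigma/\sqrt\delta,\qquad \lambda_*=\delta\ep\sigma^4\mu^m,
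\]
and the second bound in \eqref{small} follows. Near the origin, up to a quadratic polynomial,
\[
\hat v=\mu^{-m}\re G+\big(2\hat y_1+|\hat y|^2\big)\hat s^2+\tfrac12a_1\mu^{1-m}\delta^{-1}\hat y_1\hat s^2-\tfrac18a_0\mu^{-m}\delta^{-2}\hat s^4 .
\]
So $|D^3(\hat v-C_0)|=o(1)$ in $B_r$ for $r=\mu^m\delta^3$.

It remains to bound the gap. Let $\vartheta=c_1r^2$ with $c_1$ small, and suppose $\gap D^2\hat v<\vartheta$ at a point $(\hat y,\hat s)$.

If $\lambda_{\max}<\vartheta$, then $T$ exceeds its minimum by at most $2\vartheta\mu^{m-2}$. Hence the point lies in $Q'$, with $|\hat y|\le C$ and $\hat s^2\le C\vartheta$. Also $|[\Phi]|\le2\vartheta\mu^{m-2}$ for the pair formed with $x_*$, so \eqref{dy} gives $|\hat y|\le C\vartheta$.

If $\lambda_{\min}>-\vartheta$, then the point has bounded coordinates $(y,s)$ by case (i) of Step 2. We apply \eqref{dy} and \eqref{dZ} with $\gamma=2\vartheta$, and use $Z\ge Z(x_*)-\vartheta\delta\mu^m$. They show first that the point lies in $Q'$, and then that $|\hat y|+\hat s^2\le C\vartheta$.

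In both cases the point lies in $B_r$ if $c_1$ is small. This proves \eqref{socket}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:steer}]
The cubics with $T\equiv0$ have the form $\re(\alpha z^3+\beta z^2x_3+\gamma zx_3^2)+tx_3^3$. Consider those for which $x\mapsto(\Phi,\Psi)$ is injective. By \eqref{pos}, they satisfy $\gap D^2C(x)\ge c|x|$. Each direction in the kernel of this map imposes four independent real conditions, so the remaining cubics form a set of codimension at least two. We can therefore join $C_0$ to $P$ by a path of cubics along which $c$ is uniform.

Suppose that an achronal function $v$ vanishes to second order at $0$ and has $T\ge0$. Suppose also that $|D^3(v-C)|\le\rho_0$ in $B_r$ for a cubic $C$ on the path, and that $\gap D^2v\ge\vartheta$ outside $B_r$. Let $C'$ be a cubic on the path with $|D^3(C'-C)|\le\rho_0$. Take a cutoff $\chi$ equal to $1$ on $B_1$ and supported in $B_2$, and a well $k$ supported in $B_1$ with $D^2k=D^2(-|z|^2)$ near $0$. For $\kappa=c\min\{r,\vartheta\}$, set
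\[
v'=v+\chi(x/\kappa)(C'-v)+\sqrt{\rho_0}\,\kappa^3k(x/\kappa).
\]
Then $|D^3(v'-C)|=O(\sqrt{\rho_0})$ in $B_r$, and $D^2v'=O(\kappa)$ in $B_{2\kappa}$. If $\rho_0$ and $c$ are small, it follows that $v'$ is achronal and that $\gap(D^2v'(x)-D^2v'(0))\ge c\min\{|x|,\kappa\}$.

In $B_\kappa$ we have $T\ge-4\sqrt{\rho_0}\,\kappa$, with equality at $0$. Elsewhere $T\ge-O(\rho_0\kappa)$. So $T$ is minimal at $0$. After we subtract a quadratic polynomial, $v'$ equals $C'$ in $B_{c\kappa}$ and satisfies our hypotheses with $C'$ in place of $C$ and with $r,\vartheta$ comparable to $\kappa$. A fixed number of such steps leads from $\hat v$ to $P$.
\end{proof}

\section{A key stability estimate}\label{sec:key}
We fix the objects of Proposition \ref{loop}. The parameters of Section \ref{sec:loop} are no longer needed, and we reuse their names.

If $p$ is a small multilinear polynomial, then $P+p=cP(x-x_0)+l(x)$ with $c$ near $1$, $x_0$ near $0$, and $l$ affine. We set
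\begin{equation}\label{Up}
U_p(x)=c^{-2}U(c(x-x_0))+l(x).
\end{equation}
This function equals $P+p$ outside $B_{1/3}$, and its Hessians in $B_1$ lie in $\Sigma$.

\begin{prop}\label{key}
For every $\vartheta>0$ there exist $\delta_0>0$ and a compact set $\Sigma'\supset\Sigma$, with $\Theta\Sigma'=\Sigma'$ and $\Sigma'\cup\Pi$ achronal, such that the following holds. Assume $F$ is normalized and vanishes on $\Sigma'$, and assume $F(D^2v)=0$ and $|v-U|\le\delta\le\delta_0$ in $B_{10}$. Then there is a multilinear $p$, with $|p|\le\delta$ on $[-1,1]^3$, such that
\[
|v-U_p|\le30\,\vartheta\delta\quad\text{in }B_1 .
\]
\end{prop}

The proof rests on the following lemma, which we prove in the appendix.

\begin{lem}\label{linear}
For every $\vartheta>0$ there is a smooth function $a\ge1$, equal to $1$ outside $(-1,1)$, with the following property. If $e$ solves $\sum_ia(x_i)e_{ii}=0$ and $|e|\le1$ in $(-4,4)^3$, and $p$ is the multilinear polynomial that agrees with $e$ at the vertices of $[-1,1]^3$, then $|e-p|\le\vartheta$ in $[-1,1]^3$.
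\end{lem}

\begin{proof}[Proof of Proposition \ref{key}]
Write $m=(M_{23},M_{13},M_{12})$, so that $m=x$ when $M=D^2P(x)$. With $a$ as in Lemma \ref{linear}, let
\[
G(M)=\sum_ia(m_i)M_{ii},\qquad \Gamma=\{M:\ G(M)=0,\ \ \tfrac13\le|m|\le9,\ \ \max_i|M_{ii}|\le\varsigma\}.
\]
For small $\varsigma$, the gradient of $G$ is positive definite on the slab $\{\max_i|M_{ii}|\le\varsigma\}$. So $\Gamma\cup\Pi$ is achronal. Let $\Sigma'=\Sigma\cup\bigcup_j\Theta^j\Gamma$. By Proposition \ref{loop}, $\Sigma'\cup\Pi$ is achronal if $\varsigma$ is small enough.

Every normalized $F$ that vanishes on $\Gamma$ equals $G(M)/\sum_ia(m_i)$ near the matrices $D^2P(x)$ with $\frac13<|x|<9$. Suppose the conclusion fails for sequences $F_j$, $v_j$ and $\delta_j\to0$. By Theorem \ref{savin}, a subsequence of $e_j=(v_j-P)/\delta_j$ converges locally smoothly in this shell to a function $e$ with
\[
\mathcal Le:=\sum_ia(x_i)e_{ii}=0,\qquad |e|\le1 .
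\]
For any multilinear $p$, both $v_j$ and $U_{\delta_jp}$ solve the equation for $F_j$ in $B_1$. The comparison principle gives, in the limit,
\begin{equation}\label{hole}
\max_{\partial B_{1/2}}|e-p|\le\max_{\partial B_1}|e-p| .
\end{equation}

Let $e_0$ solve $\mathcal Le_0=0$ in $B_8$ with $e_0=e$ on $\partial B_8$, and let $p$ be the polynomial given by Lemma \ref{linear} for $e_0$. Put $\mu=\max_{\partial B_{1/2}}|e-e_0|$. The concave function $8-|x|$ is a supersolution for $\mathcal L$, so $|e-e_0|\le\frac{14}{15}\mu$ on $\partial B_1$. Now \eqref{hole} gives $\mu-\vartheta\le\frac{14}{15}\mu+\vartheta$, that is, $\mu\le30\vartheta$. Hence $|e-p|\le29\vartheta$ on $\partial B_1$. By the comparison principle, $|v_j-U_{\delta_jp}|\le30\vartheta\delta_j$ in $B_1$ for large $j$, which is a contradiction.
\end{proof}

\section{Stable singularities}\label{sec:stable}
We take $\vartheta=\lambda/1000$ in Proposition \ref{key}.

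\begin{prop}\label{iterate}
There is $\varepsilon_1>0$ such that the following holds. If $F$ is normalized, $|F|\le\varepsilon_1$ on $\Sigma'$, $|F(D^2u)|\le\varepsilon_1$ in $B_{10}$, and $|u-P|\le\varepsilon_1$ on $\partial B_{10}$, then $u$ is not twice differentiable at some point.
\end{prop}

\begin{proof}
We have $F^-_{\Sigma'}-\varepsilon_1\le F\le F^+_{\Sigma'}+\varepsilon_1$. So the normalized operator $\min\{\max\{F,F^-_{\Sigma'}\},F^+_{\Sigma'}\}$ vanishes on $\Sigma'$ and differs from $F$ by at most $\varepsilon_1$. We may therefore assume that $F=0$ on $\Sigma'$ and $|F(D^2u)|\le2\varepsilon_1$.

The operators $(-1)^jF\circ\Theta^j$ vanish on $\Sigma'$. There are only six of them, and each is a positive multiple of an operator that satisfies (F3). Let $F_j$ be their normalizations.

Fix a small $\delta\le\delta_0/2$, and take $\varepsilon_1$ much smaller than $\lambda\delta$. We construct functions $u_j$ on $\bar B_{10}$ with
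\begin{equation}\label{ind}
|F(\Theta^jD^2u_j)|\le2\varepsilon_1\qquad\text{and}\qquad|u_j-U|\le\delta .
\end{equation}
By \eqref{comp}, we can start with $u_0=u$. Given $u_j$, we have $|F_j(D^2u_j)|\le C\varepsilon_1$, with $C$ independent of $j$. So $u_j$ is within $C\varepsilon_1$ of the solution $v$ of $F_j(D^2v)=0$ with the same boundary values, and $|v-U|\le2\delta$. Proposition \ref{key} gives a multilinear $p$ with
\[
|u_j-U_p|\le60\vartheta\delta+C\varepsilon_1\le\lambda\delta/4\quad\text{in }B_1 .
\]
With $c,x_0,l$ as in \eqref{Up}, we define
\[
u_{j+1}(x)=\lambda^{-1}\Big(q(x)-c^2(u_j-l)\big(x_0+c^{-1}\phi(x)\big)\Big).
\]
This transformation takes $U_p$ to $U$, and it relates the Hessians by $D^2u_j=\Theta D^2u_{j+1}$. Hence \eqref{ind} holds for $j+1$.

The maps $x\mapsto x_0+c^{-1}\phi(x)$ send $\bar B_{10}$ into $B_1$. Since $S^6=\rho^2I$ and $\lambda^6=\rho^4$, we have $u_{6j}(x)=r_j^{-2}u(y_j+r_jx)$ up to a quadratic polynomial. Here $r_j\to0$, and the closed balls $\bar B_{10r_j}(y_j)$ decrease to a point $y_\infty$. If $u$ were twice differentiable at $y_\infty$, then the distance from $u_{6j}$ to the space of quadratic polynomials would tend to zero. But $U$ is not quadratic, so this contradicts \eqref{ind} when $\delta$ is small.
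\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $\varepsilon_0=\varepsilon_1/3$. For $R'$ large, the set
\[
\Sigma^*=\Sigma'\cup\Pi\cup\{N:\tr N=0,\ \|N\|\ge R'\}
\]
is achronal. Let $F_0=F^-_{\Sigma^*}$. This operator equals $\frac13\tr M$ when the traceless part $M^\circ$ of $M$ has norm at least $R'$. For small $\varsigma>0$, we mollify $F_0$ at scale $\varsigma$ with an even kernel and call the result $F_0^\varsigma$. We set
\begin{equation}\label{F1}
F_*(M)=(1-\varsigma)F_0^\varsigma(M)+\tfrac\varsigma3\tr M .
\end{equation}
Then $F_*$ is smooth and normalized, $\frac\varsigma3I\le DF_*\le I$, and $|F_*-F_0|\le C\varsigma$. Also $F_*(M)=\frac13\tr M$ for $\|M^\circ\|\ge R'+1$. We take $\varsigma$ so small that $|F_*|\le\varepsilon_0$ on $\Sigma'$. One more smallness condition on $\varsigma$ is imposed in Section \ref{sec:generic}.

Let $\mathcal E$ consist of the matrices $M-F_*(M)I$, where $M$ runs through a finite $\varepsilon_0$-net of $\Sigma'$. Then $F_*=0$ on $\mathcal E$, which proves (1). If $F$ and $u$ are as in (2), then the normalization $\hat F$ satisfies $|\hat F|\le3\varepsilon_0$ on $\Sigma'$ and $|\hat F(D^2u)|\le\varepsilon_0$. Proposition \ref{iterate} completes the proof.
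\end{proof}

\section{Generic operators}\label{sec:generic}
We set $\Lambda_0=6/\varsigma$ and take $\Lambda\ge\Lambda_0$. Let $\mathcal A=\{A\in\Sym:\Lambda^{-1}I<A<\Lambda I\}$. We fix $g$ and a smooth $f$.

\begin{defn}
An operator $F\in\FL$ is \emph{regular} if it is smooth and $DF$ takes values in a compact subset of $\mathcal A$. A pair $(F,x_0)$ is \emph{good} if $F$ is regular, $x_0$ is in the regular set of $u_F$, and:
\begin{enumerate}
\item the cubic term $C$ of the Taylor expansion of $u_F$ at $x_0$ is nondegenerate;
\item $M_0=D^2u_F(x_0)$ is nonzero, and $D^2u_F=M_0$ only on a null subset of the regular set.
\end{enumerate}
The \emph{state} of the pair is $(A,C)$, where $A=DF(M_0)$.
\end{defn}

Regular operators are dense in $\FL$. If (1) holds at $x_0$, then $D^2u_F$ is injective near $x_0$. Only countably many of its level sets have positive measure, so (2) holds at points arbitrarily close to $x_0$. Differentiating the equation gives $A:D^2C(x)=\ell\cdot x$, where $\ell=Df(x_0)$.

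For a ball $B\subset B_1$, let $\mathcal O_B$ be the interior of the set of $F\in\FL$ with the following property:
\begin{equation}\label{robust}
\begin{gathered}
\text{there is $\gamma>0$ such that every continuous $v$ with $|v-u_F|\le\gamma$ and}\\
\text{$|F(D^2v)-f|\le\gamma$ fails to be twice differentiable at some point of $B$.}
\end{gathered}
\end{equation}

\begin{prop}\label{dense}
If $(F,x_0)$ is good and $x_0\in B$, then $F$ lies in the closure of $\mathcal O_B$.
\end{prop}

We need two lemmas. The first describes the effect of changing $F$ in a small ball around $M_0$.

\begin{lem}\label{insert}
Let $(F,x_0)$ be good, with state $(A,C)$. Let $H\in C_c^\infty(\Sym)$ satisfy $A+DH\in\mathcal A$ and $\tr(A+DH)\ge c_1>0$. Let $V\in C^{1,1}_{\rm loc}(\rr^3)$ be smooth away from one point. Assume that $V=C$ and $\operatorname{dist}(D^2C,\supp H)\ge1$ outside $B_R$, and that
\[
|A:D^2V+H(D^2V)-\ell\cdot x|\le\tau\quad\text{in }B_R .
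\]
For small $r$, the operator $F_r(M)=F(M)+rH((M-M_0)/r)$ is regular. There are constants $\tau_0$ and $C_2$, depending only on $c_1$ and on bounds for $A$ and $A^{-1}$, such that if $\tau\le\tau_0$, then
\[
\limsup_{r\to0}\ \sup_{x\in B_R}\big|r^{-3}(u_{F_r}-q_r)(x_0+rx)-V(x)\big|\le C_2\tau R^2
\]
for suitable quadratic polynomials $q_r$ with $D^2q_r=M_0$.
\end{lem}

\begin{proof}
Regularity of $F_r$ is clear. Write $u=u_F$ and $u_r=u_{F_r}$. We have $F_r-F=O(r)$ everywhere. Also $F_r(D^2u)=f$ on the part of the regular set where $D^2u\notin M_0+r\supp H$. The complement of this part is relatively closed, and its measure tends to zero by (2). Hence \eqref{abp} gives $\|u_r-u\|_{L^\infty}=o(r)$.

Fix a small ball $B'$ centered at $x_0$, such that $D^2u$ is an embedding near $\bar B'$ and $DF(D^2u)$ is close to $A$ there. Near $\partial B'$ the Hessians of $u$ stay away from $M_0$, so Theorem \ref{savin} gives $u_r-u=o(r)$ in every $C^k$ norm there. By the implicit function theorem, there is a smooth solution $\hat u$ of $F(D^2\hat u)=f$ in $B'$ with $\hat u=u_r$ on $\partial B'$ and $\|\hat u-u\|_{C^4}=o(r)$.

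Let $X=(x-x_0)/r$ and $W=\hat u+r^3(V-C)(X)$. For $|X|\le R$ we have $D^2W=M_0+rD^2V(X)+o(r)$, and therefore $|F_r(D^2W)-f|\le(\tau+o(1))r$. For $|X|\ge R$ we have $W=\hat u$, and $D^2W$ is at distance at least $r/2$ from $M_0+r\supp H$.

Now consider
\[
\mathcal G(X)=R^2\big(L+R^{-2}A^{-1}X\cdot X\big)^{-1/4},
\]
with $L$ large in terms of $A$. A computation gives $D^2\mathcal G\le-cI$ in $B_R$, and $A:D^2\mathcal G\le-c\|D^2\mathcal G\|$ everywhere. Moreover, $D^2\mathcal G$ is bounded independently of $R$. It follows that for a suitable constant $C_3$, and for $\tau\le\tau_0$ and any small $\tau'>0$, the functions $W\pm C_3(\tau+\tau')r^3\mathcal G(X)$ are a supersolution and a subsolution of $F_r(D^2\cdot)=f$ in $B'$ once $r$ is small. So $|u_r-W|\le C_3(\tau+\tau')r^3\mathcal G$.

Finally, let $q_r$ have Hessian $M_0$ and agree with $\hat u$ to first order at $x_0$. Then $r^{-3}(W-q_r)(x_0+rX)\to V(X)$ uniformly in $B_R$, and the lemma follows.
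\end{proof}

\begin{lem}\label{states}
Let $(F,x_0)$ be good. Let $A'\in\mathcal A$, and let $C'$ be a nondegenerate cubic with $A':D^2C'(x)=\ell\cdot x$. Then there are good pairs that converge to $(F,x_0)$ and whose states converge to $(A',C')$.
\end{lem}

\begin{proof}
For each $A'$, the cubics with $A':D^2C'(x)=\ell\cdot x$ form an affine space of dimension seven. The degenerate ones form a set of dimension at most four. So the set $\mathcal X$ of all admissible $(A',C')$ is connected. The subset for which the conclusion holds is closed and nonempty. To see that it is open, it suffices to prove the lemma when $(A',C')$ lies in a neighborhood of the state $(A,C)$ whose size is locally uniform in the state and in $\ell$.

Let $V=C+\chi(C'-C)$, where $\chi$ is a fixed cutoff equal to $1$ near $0$. Then $D^2V$ is $C^1$-close to an injective linear map. It therefore has a smooth left inverse $\pi:\Sym\to\rr^3$ with bounded derivative. Let $H_1(M)=\chi_1(M)\,(A'-A):M$, with $\chi_1$ a fixed cutoff equal to $1$ near $0$. The function
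\[
\varrho(x)=\ell\cdot x-A:D^2V-H_1(D^2V)
\]
is small in $C^1$, has support in a fixed ball, and vanishes near $0$. Put $H=H_1+\chi_2\,\varrho\circ\pi$, where $\chi_2$ is a cutoff equal to $1$ on the image of that ball under $D^2V$. Then $DH$ is small, $A+DH=A'$ near $0$, and Lemma \ref{insert} applies with $\tau=0$.

The rescaled operators $r^{-1}(F_r(M_0+rM)-f(x_0))$ converge locally smoothly to $A:M+H(M)$. By Theorem \ref{savin}, the rescaled solutions converge smoothly to $V=C'$ near $0$. Choosing nearby points at which (2) holds gives the required pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
Fix a cubic $C_\ell$ with $\frac13\Delta C_\ell=\ell\cdot x$, and apply Lemma \ref{states} with $A'=I/3$ and $C'=KP+C_\ell$, for a large $K$. Then replace the solution $u$ by $K^2u(\cdot/K)$, and dilate the domain and $f$ accordingly. This leaves the operator and the Hessians unchanged, and divides the cubic term and $\ell$ by $K$. Lemma \ref{insert} is unaffected by the dilation. We may therefore assume that the state $(A,C)$ is within $\gamma_0$ of $(I/3,P)$ and that $|\ell|\le\gamma_0$, where $\gamma_0$ is as small as we wish.

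The function $F_*-\frac13\tr$ is bounded, depends only on $M^\circ$, and vanishes for $\|M^\circ\|\ge R'+1$. We multiply it by a slowly varying cutoff in $\tr M$ and call the result $H$. Then $A+DH\in\mathcal A$ and $\tr(A+DH)\ge\frac12$. Let $V=U+(1-\chi)(C-P)$, where $\chi$ equals $1$ on $B_{10}$ and is supported in $B_{11}$.

The hypotheses of Lemma \ref{insert} hold with a radius $R$ that depends only on $R'$. Since $F_0$ vanishes on $\Sigma\cup\Pi$, they hold with $\tau$ bounded by a constant times $\varsigma+\gamma_0$. Neither this constant nor $R$, $\tau_0$, $C_2$ depends on $\varsigma$ or $\Lambda$. The last condition on $\varsigma$ is that it be small enough to give $\tau\le\tau_0$ and $C_2\tau R^2\le\varepsilon_0/4$ for small $\gamma_0$.

Fix a small $r$, and let $\tilde F\in\FL$ be close to $F_r$. Let $v$ be as in \eqref{robust} for $\tilde F$, with $\gamma$ small. Define
\[
G(M)=\frac{\Lambda}{3r}\big(\tilde F(M_0+rM)-f(x_0)\big),\qquad \tilde v(x)=r^{-3}(v-q_r)(x_0+rx).
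\]
Then $G$ satisfies (F3), and $|\tilde v-P|\le\varepsilon_0$ on $\partial B_{10}$. Since $F_*=0$ on $\mathcal E$ and $|\ell|\le\gamma_0$, we also have $|G|\le\varepsilon_0$ on $\mathcal E$ and $|G(D^2\tilde v)|\le\varepsilon_0$ in $B_{10}$, provided $\gamma_0$ is small in terms of $\Lambda$. By Theorem \ref{thm:stable}, $v$ is not twice differentiable at some point of $B_{10r}(x_0)$. Hence $F_r\in\mathcal O_B$, and $F_r\to F$ as $r\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
(1) Let $F$ be regular and let $B\subset B_1$ be a ball. We claim that there is a good pair $(F,x_0)$ with $x_0\in B$. Otherwise, on some open subset of the regular set of $u=u_F$, the map $e\mapsto D^3u(e,\cdot,\cdot)$ has a nontrivial kernel of constant dimension. Let $e,e'$ be smooth vector fields in this kernel. Differentiating $D^3u(e,\cdot,\cdot)=0$ in a direction $\xi$ gives
\[
D^4u(\xi,e,\cdot,\cdot)+D^3u(\partial_\xi e,\cdot,\cdot)=0 .
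\]
Contracting with $e'$ shows that $D^4u(e,e',\cdot,\cdot)=0$. Taking $\xi=e'$ then shows that $\partial_{e'}e$ lies in the kernel. So the kernel is tangent to a foliation by pieces of affine subspaces. Along these $D^2u$ is constant, and hence so is $f$. This contradicts our assumption and proves the claim.

By Proposition \ref{dense}, the open set $\mathcal O_B$ is dense in $\FL$. The intersection of these sets over all balls with rational center and radius is the required residual set.

(2) Let $F$ be regular, and let $C$ be a nondegenerate cubic with $DF(0):D^2C=0$. Take $g=tC$. By the implicit function theorem, $u_F/t\to C$ smoothly as $t\to0$. So for small $t$ there is a good pair $(F,x_0)$, and $F$ is in the closure of the open set $\mathcal O_{B_1}$ associated with this $g$. The union of these open sets over all smooth $g$ is therefore open and dense. For an operator in the union, \eqref{robust} and the comparison principle show that the solution is not classical for all boundary data close to the corresponding $g$.
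\end{proof}

\section{The parabolic problem}\label{sec:par}
\begin{proof}[Proof of Theorem \ref{thm:parabolic}]
We use the sets of operators from the proof of Theorem \ref{thm:generic}. It is enough to show that if $F\in\mathcal O_B$, then $u(\cdot,t)\notin C^2(B)$ for all large $t$.

Let $u_0$ be the initial datum. Comparison with $u_0\pm Ct$ gives $|u(\cdot,s)-u_0|\le Cs$. For a small $c=c(\Lambda)>0$, adding a positive multiple of $e^{-ct}(2-|x|^2)$ to a solution of the equation in \eqref{par} produces a supersolution, and subtracting it produces a subsolution. The comparison principle therefore gives
\[
|u(x,t)-u_F(x)|\le Ce^{-ct}\qquad\text{and}\qquad|u(x,t+s)-u(x,t)|\le Cse^{-ct}.
\]
We now pass to time slices as in \cite[Section 4]{Tu}. If $\varphi$ touches $u(\cdot,t)$ from above, then $\varphi(x)+Ce^{-ct}(t-s)$ touches $u(x,s)$ from above for $s\le t$ near $t$. The same argument applies from below. Hence $|F(D^2u(\cdot,t))-f|\le Ce^{-ct}$ in the viscosity sense. For large $t$, the function $v=u(\cdot,t)$ satisfies the conditions in \eqref{robust}, so it is not twice differentiable at some point of $B$.
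\end{proof}

\appendix
\section{}
\subsection{Proof of Lemma \ref{linear}}
Let $a\ge1$ be any smooth function equal to $1$ outside $(-1,1)$, and write $\mathcal L=\sum_ia(x_i)\partial_{ii}$. We first prove a Lipschitz estimate that does not depend on $a$. We use the method of Ishii and Lions \cite{IL}, doubling one variable only.

Fix a smooth $\psi\ge0$ that vanishes on $[-2,2]$ and equals $2$ outside $(-3,3)$. Note that $a\psi''=\psi''$. For $x=(x_1,x_2,x_3)$ and $y=(y_1,x_2,x_3)$ in $(-4,4)^3$ with $r=|x_1-y_1|\le1$, consider
\[
e(x)-e(y)-L\big(r-r^2/4\big)-\psi(y_1)-\sum_i\psi(x_i),\qquad L\ge3 .
\]
If this function has a positive value, then it attains its maximum at an interior point with $0<r<1$. There,
\[
e_{11}(x)\le-\tfrac L2+\psi''(x_1),\qquad -e_{11}(y)\le-\tfrac L2+\psi''(y_1),\qquad e_{ii}(x)-e_{ii}(y)\le\psi''(x_i)\quad(i=2,3).
\]
We multiply these by $a(x_1)$, $a(y_1)$ and $a(x_i)$, respectively, and add. This gives $0=\mathcal Le(x)-\mathcal Le(y)\le-L+4\max|\psi''|$, which fails for large $L$. So $|e_1|\le L$ in $[-2,2]^3$, and the same holds for the other derivatives. It follows that $|D(e-p)|$ is bounded in $[-2,2]^3$ by an absolute constant.

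Given a small $s>0$, choose $a\ge K$ on $[-1+s,1-s]$. Let $k$ be a smooth even convex function with $k=0$ on $[-1,1]$, $k(t)\ge|t|-1-s$, and $k''\le C/s$. Consider
\[
b(x)=C_1\sum_i\big(k(x_i)+s\big)+s\big(12-|x|^2\big).
\]
If $C_1$ is a large absolute constant, then $|e-p|\le b$ on $\partial[-2,2]^3$. The same inequality holds at the points of $[-2,2]^3$ where $|x_i|\ge1-s$ for every $i$, because $e=p$ at the vertices of $[-1,1]^3$. At all other points, $\mathcal Lb\le C/s-2sK$, which is negative for large $K$. Since $\mathcal Lp=0$, the maximum principle gives $|e-p|\le b$ in $[-2,2]^3$. In particular $|e-p|\le Cs$ in $[-1,1]^3$, and we take $s=\vartheta/C$. \qed

\end{document}
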